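# Widom Factors and Szegő–Widom Asymptotics without Smoothness on Compact Riemann Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Chebyshev problem for meromorphic functions with a single pole on a compact Riemann surface of any genus. We show that the Widom factors are bounded for every Parreau–Widom set and for every non-polar compact set with finitely many components. For planar continua the bound is an absolute constant.

In the second part we prove Szegő–Widom asymptotics for every finite union of continua whose boundary has finite length, with any upper semicontinuous weight in the Szegő class. Regions, arcs, trees and non-contractible curves are all allowed. Both results appear to be new already in the plane. We end with examples, one of which shows that the asymptotics can fail for a non-rectifiable Jordan region.

## 1. Introduction

### 1.1. The Chebyshev problem

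For a non-polar compact set $E\subset\mathbb C$, let $t_n(E)$ be the least supremum norm on $E$ of a monic polynomial of degree $n$. The *Widom factors* $W_n(E)=t_n(E)/\operatorname{cap}(E)^n$ satisfy $W_n\ge1$ and $W_n^{1/n}\to1$. Lahiry [12] carried these facts over to compact Riemann surfaces. We ask when $W_n$ is bounded, and when its asymptotics can be determined.

### 1.2. Widom factors

Boundedness is known for smooth systems of curves and arcs [16], for piecewise smooth and quasiconformal ones [14, 1, 2], and for Parreau–Widom subsets of $\mathbb R$ [7]. For an arbitrary finite union of continua the best estimate has been Andrievskii's $W_n=O(\log n)$ [1].

Pommerenke asked for a continuum with unbounded Widom factors. The history is given in [1], including a reported example for which no proof could be located. Christiansen, Simon and Zinchenko [8, §3] pose the question for sets with finitely many components, and it is listed as open in [12]. We show that no such set exists.

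### 1.3. Widom's theory

Widom [16] found the asymptotics of the norms and of the extremal polynomials for finitely many $C^{2+}$ Jordan regions. For a single region, weighted results are available for $C^{1+}$ boundaries [5]. Miña-Díaz, Rubin and Wennman [13] proved $W_n\to1$ for piecewise Dini-smooth curves. On a compact surface, Lahiry [12, Theorem 2.8] obtained Widom's asymptotics for finitely many discs with analytic boundaries and a positive analytic weight.

### 1.4. Arcs

Subsets of the line are treated in [16, 7, 9], and certain systems symmetric about it in [15]. Buchecker, Eichinger, Rubin and Wennman [4] recently settled the case of one analytic arc, confirming for such arcs a conjecture from [8]. They leave systems of arcs and curves open. On surfaces, arcs and homologically non-trivial curves are left open in [12]. We treat all these cases together, assuming only rectifiability.

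## 2. Statement of results

### 2.1. The extremal problem on a compact Riemann surface

Let $X$ be a compact Riemann surface, $P_\infty\in X$, and $\zeta$ a coordinate centred at $P_\infty$. "The plane" means $X=\widehat{\mathbb C}$, $P_\infty=\infty$, $\zeta=1/z$. As in [12], a meromorphic function is *admissible of order $n$* if it is holomorphic off $P_\infty$ and equals $\zeta^{-n}+O(\zeta^{-n+1})$ there. We take $n\geq1$ to be at least twice the genus, so that such functions exist.

Let $E\subset X\setminus\{P_\infty\}$ be compact and non-polar. A *weight* is an upper semicontinuous function $\rho:E\to[0,\infty)$ that is non-zero at infinitely many points. Put
$$M_{n,\rho}=\min\{\|\rho T\|_E:\ T\text{ admissible of order }n\},$$
and let $T_{n,\rho}$ be any minimiser.

Let $\Omega$ be the component of $X\setminus E$ containing $P_\infty$. We assume $\Omega=X\setminus E$. This loses nothing: the other components may be added to $E$ and the weight extended by zero, while for $\rho\equiv1$ the maximum principle applies. The Green function of $\Omega$ with pole at $c$ is $g(\cdot,c)$, and
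$$g:=g(\cdot,P_\infty)=-\log|\zeta|-\log\operatorname{cap}(E)+o(1).$$
The set $E$ is *regular* if $g$, extended by zero to $E$, is continuous. We write
$$W_n(E)=\frac{M_{n,1}}{\operatorname{cap}(E)^n},\qquad d\mathcal G=2\partial g,\qquad \mathrm{PW}(E)=\sum_{d\mathcal G(c)=0}g(c).$$
Critical points are always counted with multiplicity. A *Parreau–Widom set* is a regular set with $\mathrm{PW}(E)<\infty$.

**Theorem 2.1 (Totik–Widom bound).** *There is an absolute constant $C_0$ such that every Parreau–Widom set $E$, on every $X$, satisfies*
$$\limsup_{n\to\infty}W_n(E)\le C_0\,e^{\mathrm{PW}(E)}.\tag{2.1}$$
*In the plane, moreover,*
$$W_n(E)\le C_0\,e^{6\,\mathrm{PW}(E)}\qquad\text{for all }n\ge1.\tag{2.2}$$

**Corollary 2.2.** *Every non-polar compact $E\subset X\setminus\{P_\infty\}$ with finitely many components has bounded Widom factors. Every non-degenerate planar continuum satisfies $W_n(E)\le C_0$ for all $n$.*

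These are proved in §5. The dependence on $\mathrm{PW}(E)$ in (2.1) is optimal, since the upper limit equals $2e^{\mathrm{PW}(E)}$ for generic finite unions of intervals [8, §2]. We do not determine the best $C_0$.

### 2.2. Widom theory with a rough boundary

Suppose that $E$ has finitely many components, none of them a point. Then $E$ is regular, $\Omega$ has finite topology, and $g$ has finitely many critical points. For small $y_0$, the set $\{0<g<2y_0\}$ is a finite union of annuli. It has a conformal parametrisation
$$\Psi(w),\quad w=\xi+iy,\qquad g(\Psi(w))=y,\qquad \xi\in\Gamma:=\bigsqcup_j\mathbb R/\ell_j\mathbb Z,\quad\sum_j\ell_j=2\pi .$$
We call this set the *collar*. Attaching $\Gamma$ to $\Omega$ gives a compact bordered surface $Y$, on which $d\xi/2\pi$ is harmonic measure at $P_\infty$.

**Assumption 2.3.**

- (a) $E$ has finitely many components, none of them a point.
- (b) For almost every $\xi\in\Gamma$, the map $\Psi$ has a non-tangential limit $\Psi(\xi)$, and in a chart at that point $\Psi'$ has a finite non-zero non-tangential limit. The set of these $\xi$ is denoted by $\Gamma_0$.
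- (c) The function $\rho(\xi):=\rho(\Psi(\xi))$ satisfies $\int_\Gamma\log\rho\,d\xi>-\infty$.

Given (a), condition (b) holds whenever $\partial\Omega$ has finite one-dimensional Hausdorff measure (Lemma 6.1).

For $\xi\in\Gamma_0$ there is at most one other point $\xi^*\in\Gamma_0$ with $\Psi(\xi^*)=\Psi(\xi)$ (see §6). We call $\xi$ *two-sided* if $\xi^*$ exists, and *one-sided* otherwise.

Sections of flat unitary line bundles are viewed as multiplicative functions, with a fixed branch at $P_\infty$. Let $\Phi$ be the section with $|\Phi|=e^g$ and $\Phi\sim(\operatorname{cap}(E)\zeta)^{-1}$. Let $\chi_n$ be the character of $\Phi^{-n}$. Let $R_\rho$ be the outer section on $Y$ with boundary modulus $\rho$ and $R_\rho(P_\infty)>0$.

A *competitor* for a character $\chi$ is a holomorphic section $F$ of character $\chi$ with $F(P_\infty)=1$ and $R_\rho F$ bounded. Define
$$\|F\|_*=\operatorname*{ess\,sup}_{\xi\in\Gamma}\rho(\xi)\bigl(|F(\xi)|+|F(\xi^*)|\bigr),\qquad \mu_*(\rho,\chi)=\inf_F\|F\|_*.\tag{2.3}$$
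The term $|F(\xi^*)|$ is omitted at one-sided points, and the infimum is over all competitors.

**Theorem 2.4 (Szegő–Widom asymptotics).** *Under Assumption 2.3, put $\mathcal T_n=T_{n,\rho}/(\operatorname{cap}(E)\Phi)^n$.*

1. *We have $M_{n,\rho}=\operatorname{cap}(E)^n\bigl(\mu_*(\rho,\chi_n)+o(1)\bigr)$.*
2. *The $\mathcal T_n$ form a normal family in $\Omega$. Every limit along a subsequence with $\chi_n\to\chi$ is a minimiser of (2.3) for $\chi$.*
3. *Suppose that $X$ is the sphere, or that the one-sided points have positive measure. Then (2.3) has a unique minimiser $F_n$ for $\chi_n$, and $\mathcal T_n-F_n\to0$ locally uniformly in $\Omega$.*

This is proved in §7. For disjoint Jordan regions all points are one-sided, so $\mu_*$ is Widom's constant $\mu$. Thus the norm asymptotics and the locally uniform asymptotics of [12, Theorem 2.8] hold unchanged for rectifiable boundaries and Szegő weights. We make no assertion about uniform convergence up to the boundary. The examples in §8 show that neither (b) nor the hypothesis in part 3 can be deleted.

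**Corollary 2.5.** *Let $E$ be a planar continuum, and let Assumption 2.3 hold. Put $p=1$ at one-sided points and*
$$p(\xi)=\frac{|\Psi'(\xi)|^{-1}}{|\Psi'(\xi)|^{-1}+|\Psi'(\xi^*)|^{-1}}$$
*at two-sided points. Then*
$$\lim_{n\to\infty}\frac{M_{n,\rho}}{\operatorname{cap}(E)^n}=\exp\Bigl(\frac1{2\pi}\int_\Gamma\log\frac\rho p\,d\xi\Bigr).\tag{2.4}$$
*Moreover, $\mathcal T_n$ converges locally uniformly to the outer function that equals $1$ at $\infty$ and has boundary modulus proportional to $p/\rho$.*

In particular:

- $W_n\to1$ for every rectifiable Jordan curve.
- The Christiansen–Simon–Zinchenko conjecture, in the form [4, (1.3)], holds for every rectifiable arc.
- $W_n\to2$ for every connected polynomial preimage of an interval, since there $p=1/2$. For Shabat polynomials this was conjectured in [6].

**Remark 2.6.** The duality used below is classical. For one arc, the problem (2.3) and its solution are due to [4], building on [16, §11]. The treatment of characters follows [16, 12]. The kernel in §4 is a relative of one used by Andrievskii [1], whose uniform estimate of it costs a logarithm.

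Unlike these papers, we construct no trial polynomials. We apply Jensen's inequality to the second derivative of the Cauchy transform of a dual extremal measure. For this an $L^{1/2}$ estimate suffices, and Proposition 4.1 provides one without the logarithm.

## 3. Preliminary constructions

In §§3–5 the set $E$ is regular and $C$ denotes absolute constants. Terms $O(\cdot)$ may depend on $X$ and $E$. By homogeneity we assume $\rho\le1$.

### 3.1. Flat coordinates

The degree-zero divisors supported in $\Omega$ give a subgroup of the Jacobian with interior points, hence the whole Jacobian. By Abel's theorem there is therefore a meromorphic differential $\alpha$ whose zeros and poles all lie in $\Omega$. We write $f'=df/\alpha$ and call local primitives of $\alpha$ *flat coordinates*.

Fix a smooth conformal metric equal to $|\alpha|$ near $E$. Write $|z-t|$ for distance, $D(z,r)$ for discs, and $d(z)=\operatorname{dist}(z,E)$. Choose $r_0$ so that, for each $t\in E$, the disc $D(t,100r_0)$ is Euclidean in a flat coordinate and omits $P_\infty$. In the plane we take $\alpha=dz$, the Euclidean metric and $r_0=\infty$.

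As $\delta\to0$, both the area of $\{0<g<3\delta\}$ and the supremum of $d$ on this set tend to zero. "Small $\delta$" means below a threshold depending on $X$ and $E$. **In the plane no smallness is needed in §§3–4.**

### 3.2. Level curves

Put $\Omega_\delta=\{g>\delta\}$ and $L_\delta=\{g=\delta\}$, where $\delta$ is not a critical value. On $X\setminus\{P_\infty\}$ consider the probability measures
$$\nu=\frac1{2\pi}\Delta g,\qquad \omega_\delta=\frac1{2\pi}\Delta(g-\delta)^+=\frac1{2\pi}|\nabla g|\,ds\big|_{L_\delta}.$$
The first is carried by $E$. The second is the harmonic measure of $\Omega_\delta$ at $P_\infty$. If $m(z,r)$ is the mean of $g$ over the boundary of a Euclidean disc $D(z,r)$, Jensen's formula gives
$$m(z,r)=g(z)+\int\log^+\frac r{|z-s|}\,d\nu(s).\tag{3.1}$$
The same formula holds for $(g-\delta)^+$ and $\omega_\delta$.

**Lemma 3.1.** *For small $\delta$ and Borel sets $V\subset L_\delta$,*
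$$\int_Vd^2\,d\omega_\delta\le C\delta\operatorname{Area}\bigcup_{z\in V}D(z,d(z)/20).$$
*In particular, $\delta^{-1}\int d^3\,d\omega_\delta\to0$ as $\delta\to0$.*

*Proof.* For $z\in L_\delta$, Harnack's inequality gives $0<g<3\delta$ in $D(z,d(z)/2)$. Jensen's formula for $(g-\delta)^+$ then gives $\omega_\delta(D(z,d(z)/4))\le2\delta/\log2$. By the covering lemma, there are disjoint discs $D(z_i,d(z_i)/20)$, $z_i\in V$, whose fivefold enlargements cover $V$. Summing over them proves the inequality. The union in the statement lies in $\{0<g<3\delta\}$, which gives the last assertion. ∎

**Lemma 3.2.** *Let $\delta$ be small, and let $N_\delta$ be the number of critical points with $g>\delta/2$. Then*
$$\int\log^+\frac{\delta}{16\,d\,|\nabla g|}\,d\omega_\delta\le\frac{(3N_\delta+1)\delta}{2\pi}.$$
*Under Assumption 2.3(a), $d\,|\nabla g|\ge\delta/16$ on $L_\delta$ for all $\delta$ sufficiently close to zero.*

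*Proof.* Mark the points of $L_\delta$ whose gradient lines reach a critical point within $\{\delta/2<g<3\delta/2\}$. A critical point of order $k$ accounts for at most $k+1\le2k$ marks. Also mark one point on each component of $L_\delta$. By the Poincaré–Hopf theorem in $\Omega_\delta$, there are at most $N_\delta+1$ components. So there are at most $3N_\delta+1$ marks.

For unmarked $z\in L_\delta$, let $\theta(z)$ be the distance along $L_\delta$ to the nearest mark, measured by $|\nabla g|\,ds$. Put $r=\min(\delta/2,\theta(z))$. The gradient lines through an arc between consecutive marks sweep out an embedded rectangle in the coordinate $\mathcal G$. Hence a branch $\psi$ of $\mathcal G^{-1}$ maps a disc of radius $r$ injectively into $\{0<g<3\delta\}$, with the centre going to $z$.

Let $s$ be the area of $\{0<g<3\delta\}$. On the concentric disc of radius $r/2$, the mean value inequality gives $|\psi'|\le(2/r)\sqrt{s/\pi}$. So the image of this smaller disc lies in one flat chart, and Koebe's theorem gives
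$$d(z)|\nabla g(z)|\ge r/8.$$
The integrand is therefore at most $\log^+(\delta/2\theta)$, and each mark contributes at most $\delta/2\pi$ to its integral. In a collar one may take $r=\delta/2$ at every point. ∎

### 3.3. The dual differential

**Lemma 3.3.** *There are complex measures $\sigma_n$ on $E$ and holomorphic differentials $\eta_n$ on $\Omega$ such that*
$$\int\rho^{-1}d|\sigma_n|\le1,\qquad \eta_n=-\bigl(M_{n,\rho}\zeta^{n-1}+O(\zeta^n)\bigr)d\zeta\quad\text{at }P_\infty .$$
*The $\eta_n$ are uniformly bounded on compact subsets of $\Omega\setminus\{P_\infty\}$. For $z\in\Omega$ near $E$, the functions $f_n=\eta_n/\alpha$ satisfy*
$$f_n''(z)=2\int_{D(z,r_0)}\frac{d\sigma_n(t)}{(z-t)^3}+O(1),\tag{3.2}$$
*uniformly in $n$ and $z$. In the plane there is no error term.*

*Proof.* Consider functions $T$ with a pole of order at most $n$ at $P_\infty$ and no other pole. The coefficient of $\zeta^{-n}$, multiplied by $M_{n,\rho}$, is a linear functional bounded by $\|\rho T\|_E$. By the Hahn–Banach theorem it is represented by a measure $\sigma_n$ with $|\int\varphi\,d\sigma_n|\le\|\rho\varphi\|_E$ for all $\varphi\in C(E)$. Since $1/\rho$ is an increasing limit of continuous functions, $\int\rho^{-1}d|\sigma_n|\le1$.

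The orders at $P_\infty$ of the holomorphic differentials on $X$ are exactly the numbers $k-1$ with $k$ a Weierstrass gap. For $t\in E$ there is therefore a unique differential $\mathcal C_t$ with the following properties:

- its only poles are simple, with residue $1$ at $t$ and $-1$ at $P_\infty$;
- its coefficient of $\zeta^{k-1}d\zeta$ vanishes for every gap $k$.

It depends continuously on $t$, and $\mathcal C_t-dz/(z-t)$ is holomorphic and uniformly bounded in $D(t,2r_0)$. In the plane $\mathcal C_t=dz/(z-t)$. Thus $\eta_n=\int\mathcal C_t\,d\sigma_n(t)$ satisfies (3.2) and the local bounds.

For $T$ meromorphic on $X$ and holomorphic off $P_\infty$, the residue theorem gives
$$\operatorname{Res}_{P_\infty}T\eta_n=-\int T\,d\sigma_n .$$
Taking $T=1$ shows that $\eta_n$ has no pole, and taking $T=T_{n,\rho}$ shows that it vanishes to order at most $n-1$. Let $c\,\zeta^{k-1}d\zeta$ be its first non-zero term. Then $k$ is not a gap. Testing with an admissible function of order $k$ gives $k=n$ and $c=-M_{n,\rho}$. ∎

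## 4. An estimate on level curves

For a finite positive measure $\lambda$ on $E$ put
$$Q_\lambda(z)=\frac1\delta\int\Bigl(\frac{d(z)}{|z-t|}\Bigr)^3d\lambda(t),\qquad z\in L_\delta .$$

**Proposition 4.1.** *For small $\delta$ and every $\lambda$,*
$$\int Q_\lambda^{1/2}\,d\omega_\delta\le C\lambda(E)^{1/2}.$$

*Proof.* Put $U=1+Q_\nu$. We shall show that
$$\frac1\delta\int\Bigl(\frac{d(z)}{|z-t|}\Bigr)^3U(z)^{-1/2}\,d\omega_\delta(z)\le C\qquad(t\in E).\tag{4.1}$$
Integrating (4.1) in $t$ gives $\int Q_\lambda U^{-1/2}d\omega_\delta\le C\lambda(E)$. The choice $\lambda=\nu$ then gives $\int U^{1/2}d\omega_\delta\le C$. The proposition follows from
$$\Bigl(\int Q_\lambda^{1/2}d\omega_\delta\Bigr)^2\le\int Q_\lambda U^{-1/2}d\omega_\delta\int U^{1/2}d\omega_\delta .$$

To prove (4.1), fix $t$. By Lemma 3.1, the points with $|z-t|>r_0$ contribute at most $1$. For integers $k$ with $R_k:=2^k\le2r_0$ put
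$$V_k=\{z\in L_\delta:R_k/2<|z-t|\le R_k\},$$
$$m_k=\delta+m(t,R_k),\qquad x_k=\frac1\delta\int_{V_k}\Bigl(\frac d{R_k}\Bigr)^{5/2}d\omega_\delta .$$
The $m_k$ are non-decreasing. Since $d\le R_k$ on $V_k$, Lemma 3.1 gives
$$x_k\le C\sup_{V_k}(d/R_k)^{1/2}\le C.\tag{4.2}$$

Let $z\in V_k$. As $g$ is non-negative and subharmonic, $g\le3m(z,4R_k)$ on the closed disc of radius $2R_k$ about $z$. That disc contains $\partial D(t,R_k)$, so (3.1) gives
$$m_k\le4\delta+3\int\log^+\frac{4R_k}{|z-s|}\,d\nu(s).\tag{4.3}$$
We use this inequality twice.

First, $\log^+x\le x^3$ gives $m_k\le C\delta(R_k/d(z))^3U(z)$. Since $U^{-1/2}\le U^{-1/6}$, the left side of (4.1) is at most
$$1+C\sum_kx_k(\delta/m_k)^{1/6}.\tag{4.4}$$

Second, the integral in (4.3) is at most $\nu(D(t,5R_k))\log(4R_k/d(z))$. By (3.1),
$$\nu(D(t,5R_k))\log2\le m_{k+4}-m_{k+3}$$
whenever the index $k+4$ occurs. If also $m_k\ge8\delta$, it follows that
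$$m_k\le C(R_k/d(z))^{1/2}(m_{k+4}-m_{k+3})\qquad(z\in V_k).$$
Together with (4.2), this yields
$$x_k\le C\,\frac{m_{k+4}-m_{k+3}}{m_k}.\tag{4.5}$$

Split the indices into the intervals
$$I_0=\{k:m_k<8\delta\},\qquad I_j=\{k:2^{j+2}\delta\le m_k<2^{j+3}\delta\}\quad(j\ge1).$$
Each is bounded above. For $j\ge1$, apply (4.2) to the last four indices of $I_j$ and (4.5) to the others. The latter terms telescope, so $\sum_{I_j}x_k\le C$.

If $k_0=\max I_0$, Jensen's formula for $(g-\delta)^+$ gives
$$\sum_{k<k_0}x_k\le\frac1\delta\,\omega_\delta\bigl(\overline{D}(t,R_{k_0}/2)\bigr)\le\frac{m_{k_0}}{\delta\log2}\le C.$$
So $\sum_{I_0}x_k\le C$ as well. Hence (4.4) is at most $1+C\sum_j2^{-j/6}$, which proves (4.1). ∎

## 5. Proof of Theorem 2.1

Let $E$ be a Parreau–Widom set. We keep the weight for later use. Put $a_n=M_{n,\rho}/\operatorname{cap}(E)^n$ and $\gamma=d\mathcal G/\alpha$, so that $|\gamma|=|\nabla g|$ near $E$. Define
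$$h_n=\frac{|f_n|e^{ng}}{|\gamma|}=\Bigl|\frac{\eta_n\Phi^n}{d\mathcal G}\Bigr|,\qquad v_n=\frac{|f_n''|e^{ng}}{n^2|\gamma|^3}.$$
Then $h_n(P_\infty)=a_n$.

Let $\Sigma$ consist of $P_\infty$, the critical points of $g$, and the zeros and poles of $\alpha$. The function $\log v_n$ is subharmonic in $\Omega\setminus\Sigma$. At a point where $\alpha$ has order $s$, the operation $f\mapsto f'$ lowers the order by at most $s+1$. Hence $v_n$ is bounded near $P_\infty$. At any other $c\in\Sigma$ it has a pole of order at most $e_c$, where $e_c=3\operatorname{ord}_cd\mathcal G$, increased by $2$ if $c$ is a zero or pole of $\alpha$. In particular, $\sum e_cg(c)<\infty$.

Choose a non-critical $\delta\in[\frac1{2n},\frac1n]$. In what follows $n$ is large, except in the plane, where it is arbitrary. By (3.2),
$$v_n\le C\Bigl(\frac\delta{d\,|\nabla g|}\Bigr)^3\Bigl(Q_{|\sigma_n|}+O(d^3/\delta)\Bigr)\qquad\text{on }L_\delta.\tag{5.1}$$
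Let $u_n$ be the harmonic function in $\Omega_\delta$ with boundary values $\log^+v_n$. Proposition 4.1, Lemmas 3.1 and 3.2, and $\log^+x\le2\sqrt x$ give
$$u_n(P_\infty)=\int\log^+v_n\,d\omega_\delta\le C+\tfrac32\delta N_\delta.\tag{5.2}$$
Here $\delta N_\delta\le\sum_{d\mathcal G(c)=0}\min(\delta,2g(c))$. This is at most $2\,\mathrm{PW}(E)$ and tends to zero with $\delta$. By the maximum principle,
$$\log^+v_n\le u_n+\sum_ce_c\,g(\cdot,c)\qquad\text{in }\Omega_\delta.\tag{5.3}$$

In the plane $f_n=M_{n,\rho}z^{-n-1}+\cdots$, so $v_n(\infty)=a_n(n+1)(n+2)/n^2\geq a_n$. Also $\sum e_cg(c)=3\,\mathrm{PW}(E)$. Evaluating (5.3) at $\infty$ proves (2.2).

For (2.1) we compare $v_n$ with $h_n$.

**Lemma 5.1.** *The $h_n$ are locally uniformly bounded in $\Omega\setminus\Sigma$, and $h_n-v_n\to0$ locally uniformly there.*

*Proof.* All estimates are locally uniform in $\Omega\setminus\Sigma$. By (5.2), (5.3) and Harnack's inequality, $|f_n''|=O(n^2e^{-ng})$.

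For each fixed non-critical $y>0$, the $\eta_n$ are uniformly bounded on $L_y$. Hence
$$\log h_n\le O(1)+ny+\sum_{d\mathcal G(c)=0}g(\cdot,c)\qquad\text{in }\Omega_y.$$
Since $y$ is arbitrary, $|f_n|\le e^{-ng+o(n)}$. Cauchy's estimate on discs of radius $1/n$ gives the same bound for $f_n'$.

Integrate $f_n''$ along the gradient line from $z$ up to the level $g(z)+\varepsilon$, with $\varepsilon$ small and fixed. This gives
$$|f_n'(z)|\le e^{-n(g(z)+\varepsilon)+o(n)}+O(n^2)\int_0^\varepsilon e^{-n(g(z)+y)}dy=O(ne^{-ng(z)}).$$
A second integration gives $|f_n|=O(e^{-ng})$. So the local branches of $H_n=f_n\Phi^n$ are bounded, and therefore so are their derivatives. Differentiating $f_n=H_n\Phi^{-n}$ twice yields $n^{-2}f_n''\Phi^n=\gamma^2H_n+O(1/n)$. ∎

Fix $y>0$ with $L_y\cap\Sigma=\emptyset$, and recall that $\int g(\cdot,c)\,d\omega_y=\min(g(c),y)$. The Poisson–Jensen inequality for $h_n$ in $\Omega_y$, followed by Lemma 5.1, (5.2) and (5.3), gives
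$$\log a_n\le\mathrm{PW}(E)+\int\log^+h_n\,d\omega_y\le\mathrm{PW}(E)+C+\sum_ce_c\min(g(c),y)+o(1).$$
Let $n\to\infty$ and then $y\to0$. The sum tends to zero by dominated convergence, which proves (2.1). ∎

*Proof of Corollary 2.2.* If no component is a point, then $E$ is regular with finitely many critical points, and (2.1) applies. Point components do not affect the capacity. They are handled by multiplying by one fixed admissible function that vanishes at them. For a planar continuum $\mathrm{PW}(E)=0$, and (2.2) applies. ∎

## 6. The boundary correspondence

From now on constants may depend on $X$, $E$ and $\rho$. We choose the collar disjoint from $\Sigma$ and inside the region where the metric is $|\alpha|$. We put $\Psi'=\Psi^*\alpha/dw$, so that $|\Psi'|=1/|\gamma|$. Functions on the collar are written in the variable $w$. For standard facts on Hardy and Smirnov classes we refer to [10].

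**Lemma 6.1.** *If Assumption 2.3(a) holds and $\partial\Omega$ has finite length, then (b) holds.*

*Proof.* Cover $\partial\Omega$ by finitely many discs centred on it, with radii $r_i<\varepsilon$ and $\sum r_i\le C$. There is a Lipschitz function $\varphi_\varepsilon$ that vanishes on these discs, equals $1$ outside their doubles, and satisfies $\int|\nabla\varphi_\varepsilon|\,dA\le C$.

The function $u_\varepsilon=(\varphi_\varepsilon\circ\Psi)\Psi'$ vanishes near $\Gamma$ and equals $\Psi'$ outside a shrinking neighbourhood of $\Gamma$. Since $\Psi$ is injective,
$$\int|\bar\partial u_\varepsilon|\,dA(w)\le\int\bigl(|\nabla\varphi_\varepsilon|\circ\Psi\bigr)|\Psi'|^2dA(w)\le C .$$
On each annulus apply the Cauchy–Pompeiu formula in the variable $e^{2\pi iw/\ell_j}$, and take a weak limit as $\varepsilon\to0$. This writes $\Psi'$ as the Cauchy integral of a finite measure on the unit circle, plus a function holomorphic across that circle.

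So $\Psi'$ has finite non-tangential limits almost everywhere. They are non-zero almost everywhere by Privalov's uniqueness theorem. Integration gives the limits of $\Psi$. ∎

Let $\xi\in\Gamma_0$, and use the flat coordinate $z$ centred at $\Psi(\xi)$. Then
$$\frac{\Psi(\xi+\varepsilon w)}{\varepsilon\Psi'(\xi)}\to w\quad(\varepsilon\to0),\qquad\text{locally uniformly in }\operatorname{Im}w>0.\tag{6.1}$$
Let $z\to0$ in a closed subsector of the half-plane $\operatorname{Im}(z/\Psi'(\xi))>0$. By Rouché's theorem, $z$ eventually lies in $\Omega$, and
$$\Psi^{-1}(z)=\xi+(1+o(1))\,z/\Psi'(\xi).\tag{6.2}$$
Distinct points of $\Gamma_0$ with the same image therefore have disjoint half-planes. So there are at most two such points, and $\Psi'(\xi^*)/\Psi'(\xi)<0$.

Call a compact subset $S\subset\Gamma_0$ of a short arc a *piece* if it has the following properties:

- $\Psi(S)$ lies in a disc of radius $r_0/4$;
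- $\Psi'$ is continuous on $S$, and $\Psi$ is bi-Lipschitz on $S$;
- both (6.1) and
$$\Psi(\xi')-\Psi(\xi)=(1+o(1))\Psi'(\xi)(\xi'-\xi)\qquad(\xi'-\xi\to0)\tag{6.3}$$
hold uniformly for $\xi,\xi'\in S$.

Compact subsets of pieces are pieces.

**Lemma 6.2.** *Under (a) and (b), $\Gamma$ is a countable disjoint union of pieces and a null set. The map $\xi\mapsto\xi^*$ preserves null sets.*

*Proof.* Egorov's theorem gives compact sets of nearly full measure on which $\Psi'$ converges uniformly in cones of each fixed aperture. On such a set $\Psi'$ is continuous and (6.1) is uniform. Integrating $\Psi'$ along the legs of the right isosceles triangle over $[\xi,\xi']$ gives (6.3). So compact subsets of small diameter are pieces, and the first assertion follows by exhaustion.

The same integration shows that $\Psi$ is locally Lipschitz on the set of $\xi\in\Gamma_0$ for which $|\Psi'|\le k$ in the right-angled cone at $\xi$ of height $y_0$. These sets, $k\in\mathbb N$, cover $\Gamma_0$. Hence a null subset of $\Gamma_0$ has an image of zero length, whose preimage in every piece is null. ∎

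## 7. Szegő–Widom asymptotics

We first isolate the local inequality that gives the exact constant. For $A>1$ put
$$k_A(s)=\frac{2A\,(e^{-is}-e^{-A})}{(1-e^{-2A})(s^2+A^2)},\qquad K_A(s)=\bigl|k_A''(\operatorname{Re}s-i|\operatorname{Im}s|)\bigr|.$$
The only pole of $k_A$ is $iA$, with residue $-ie^A$. In $\operatorname{Im}s\le1$ we have $|k_A(s)|\le C_A(1+|s|)^{-2}$. Hence $K_A(s)\le C_A(1+|s|)^{-2}$, and $k_A''$ belongs to $H^1$ of the lower half-plane. Consequently,
$$\int_{\mathbb R}K_A(s-x)\,dx\le\int_{\mathbb R}|k_A''(x)|\,dx=:2\pi\kappa_A\qquad(s\in\mathbb C).\tag{7.1}$$
The function $2A/(x^2+A^2)$ has integral $2\pi$, and its first two derivatives have $L^1$ norm $O(1/A)$. So $\kappa_A\to1$ as $A\to\infty$.

**Lemma 7.1.** *Let $\sigma$ be a complex Radon measure on $\{\operatorname{Im}s\le0\}$ with $|\sigma|(D(0,r))=O(r)$. Put $\varphi(w)=2\int(w-s)^{-3}d\sigma(s)$. If $\varphi(iy)=O(e^{-y})$ for $y\ge1$, then*
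$$e^A|\varphi(iA)|\le\int K_A\,d|\sigma|.$$

*Proof.* In $\operatorname{Im}w\ge1$ we have $\varphi(w)=O(|w|)$. So $\varphi(w)e^{-iw}/w$ has exponential type there. It is bounded on the line $\operatorname{Im}w=1$ and on the imaginary ray. By the Phragmén–Lindelöf principle in the two quadrants, it is bounded. Thus $k_A\varphi=O(1/|w|)$ at infinity in this half-plane.

Next, $\int_{\operatorname{Im}w=1}|k_A(w)||w-s|^{-3}|dw|\le C_A(1+|s|)^{-2}$, and the right side is $|\sigma|$-integrable. So
$$I=\int_{\operatorname{Im}w=1}k_A\varphi\,dw$$
converges absolutely, and Fubini's theorem applies.

Insert the factor $(1-i\varepsilon w)^{-1}$, close the contour upwards, and let $\varepsilon\to0$. This gives $I=2\pi e^A\varphi(iA)$. Closing the contour downwards for each $s$ gives $I=-2\pi i\int k_A''\,d\sigma$. ∎

Now let Assumption 2.3 hold. By §5 the $a_n$ are bounded. The bounded sections $B_n=R_\rho\mathcal T_n$ have boundary modulus at most $a_n$, so
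$$|B_n|\le a_n\quad\text{in }\Omega,\qquad a_n\ge R_\rho(P_\infty)>0.\tag{7.2}$$
In particular, the $\mathcal T_n$ form a normal family.

The differentials $\eta_n\Phi^n$ are holomorphic apart from a simple pole at $P_\infty$, of residue $-a_n$. They form a normal family by Lemma 5.1 and the maximum principle near $\Sigma$.

Every subsequence therefore has a further subsequence along which
$$a_n\to a,\quad\chi_n\to\chi,\quad B_n\to B,\quad\eta_n\Phi^n\to\eta,\quad|\sigma_n|\to\tau\ \text{ weakly}.\tag{7.3}$$
We work along this subsequence. Lower semicontinuity of $1/\rho$ gives $\int\rho^{-1}d\tau\le1$. Put $h=|\eta/d\mathcal G|$. By Lemma 5.1, $v_n\to h$ locally uniformly in the collar.

### 7.1. Proof of Theorem 2.4: Part I

We prove that $a\le\mu_*(\rho,\chi)$.

**Step 1: boundary values of $h$.** Take $\delta=1/n$ in (5.1). Lemmas 3.1 and 3.2 and Proposition 4.1 give
$$\int_\Gamma v_n(\xi+i/n)^{1/2}d\xi\le C.$$
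The function $v_n^{1/4}$ is subharmonic in the collar and uniformly bounded on $y=y_0$. Let $\Pi_y$ be the half-plane Poisson kernel, acting on periodic functions. Then
$$v_n^{1/4}(\cdot+iy)\le\Pi_{y-y_1}*v_n^{1/4}(\cdot+iy_1)+Cy\qquad(0<y_1<y\le y_0).\tag{7.4}$$
With $y_1=1/n$, the maximal theorem in $L^2$ gives
$$\int_\Gamma(v_n^\#)^{1/2}d\xi\le C,\qquad v_n^\#(\xi):=\sup_{1/n\le y\le y_0}v_n(\xi+iy).\tag{7.5}$$

Fix $A>1$, and let $q$ be a weak $L^2$ limit point of $q_n=v_n^{1/4}(\cdot+iA/n)$. Passing to the limit in (7.4) with $y_1=A/n$ gives $h^{1/4}(\cdot+iy)\le\Pi_y*q+Cy$. So $h^{1/4}$ has a harmonic majorant near $\Gamma$. Its boundary values exist and satisfy
$$h^{1/4}\le q\quad\text{a.e. on }\Gamma.\tag{7.6}$$

**Step 2: rescaling.** Fix a piece $S$ and a flat disc $D_0$ of radius $r_0/2$ whose concentric half contains $\Psi(S)$. For $\xi\in S$, let $\sigma_{n,\xi}$ be the image of $n\sigma_n|_{D_0}$ under $t\mapsto n(t-\Psi(\xi))/\Psi'(\xi)$. Put
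$$I_n(\xi)=\int K_A\,d|\sigma_{n,\xi}|.$$
For $\Lambda>1$ let
$$S_n=\{\xi\in S:\ v_n^\#(\xi)\le\Lambda\ \text{ and }\ |\sigma_n|(D(\Psi(\xi),r))\le\Lambda r\text{ for all }r>0\}.$$
By (7.5), the covering lemma and the bi-Lipschitz property,
$$|S\setminus S_n|\le C\Lambda^{-1/2}+C_S\Lambda^{-1}.\tag{7.7}$$
We claim that
$$v_n(\xi+iA/n)\le I_n(\xi)+o(1)\qquad\text{uniformly for }\xi\in S_n.\tag{7.8}$$

Suppose that this fails along points $\xi_n\in S_n$. We have $|\sigma_{n,\xi_n}|(D(0,r))\le C_S\Lambda r$, so a subsequence of these measures converges vaguely to a measure $\sigma$ with the same bound. By the uniformity of (6.1) and Rouché's theorem, their supports eventually miss each compact subset of the upper half-plane. So $\sigma$ is carried by the closed lower half-plane.

The growth bound makes the tails of the integrals in (3.2) uniformly small after rescaling. Hence, for $\operatorname{Im}w>0$,
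$$n^{-2}f_n''\bigl(\Psi(\xi_n+w/n)\bigr)\,\Psi'(\xi_n+w/n)^3\to\varphi(w):=2\int\frac{d\sigma(s)}{(w-s)^3}.$$
The left side has modulus $v_n(\xi_n+w/n)e^{-\operatorname{Im}w}$. Therefore $|\varphi(iy)|\le\Lambda e^{-y}$ for $y\ge1$. Lemma 7.1 gives
$$\lim v_n(\xi_n+iA/n)\le\int K_A\,d|\sigma|\le\liminf I_n(\xi_n).$$
This contradiction proves (7.8).

**Step 3: averaging.** We have $\int_SI_n\,d\xi=\int_{D_0}J_n\,d|\sigma_n|$, where
$$J_n(t)=\int_SnK_A\Bigl(\frac{n(t-\Psi(\xi))}{\Psi'(\xi)}\Bigr)d\xi .$$
The decay of $K_A$ shows that $J_n\to0$ uniformly outside any neighbourhood of $\Psi(S)$. We claim that $\limsup_n\sup_tJ_n(t)\le2\pi\kappa_A$.

Given points $t_n$, choose $\xi_n\in S$ with $\Psi(\xi_n)$ nearest to $t_n$, and substitute $\xi=\xi_n+x/n$. Since
$$|t_n-\Psi(\xi)|\ge\tfrac12|\Psi(\xi)-\Psi(\xi_n)|\ge c_S|x|/n,$$
the new integrand is dominated by a multiple of $(1+|x|)^{-2}$. Pass to a subsequence on which $n(t_n-\Psi(\xi_n))/\Psi'(\xi_n)\to s\in\mathbb C\cup\{\infty\}$. By (6.3), the upper limit of the integrand is at most $K_A(s-x)$, and it is zero if $s=\infty$. The claim follows from Fatou's lemma and (7.1). Thus
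$$\limsup_n\int_SI_n\,d\xi\le2\pi\kappa_A\,\tau(\Psi(S)).$$

By (7.5), (7.8) and Hölder's inequality,
$$\int_Sq_n\,d\xi\le|S|^{3/4}\Bigl(\int_SI_n\,d\xi+o(1)\Bigr)^{1/4}+C|S\setminus S_n|^{1/2}.$$
Let $n\to\infty$ and then $\Lambda\to\infty$, using (7.7). Apply (7.6) and let $A\to\infty$. We obtain
$$\int_Sh^{1/4}d\xi\le|S|^{3/4}\bigl(2\pi\tau(\Psi(S))\bigr)^{1/4}.$$
In particular, $|S|\inf_Sh\le2\pi\tau(\Psi(S))$ for every piece. Apply this to disjoint compact subsets of $S$ on which $h$ is nearly constant. Their images are disjoint, so we get the inequality of measures
$$\Psi_*(h\,d\xi|_S)\le2\pi\,\tau|_{\Psi(S)}.\tag{7.9}$$

**Step 4: the residue theorem.** Let $F$ be a competitor for $\chi$. Multiply (7.9) by $|F|\circ(\Psi|_S)^{-1}$ and sum over the pieces of Lemma 6.2. This gives
$$\Psi_*(|F|h\,d\xi)\le2\pi\|F\|_*\,\rho^{-1}\tau.\tag{7.10}$$
The differential $F\eta$ is single-valued and has residue $-a$ at $P_\infty$. Near $\Gamma$, the function $F\eta/dw$ is the product of the bounded section $R_\rho F$, the outer section $R_\rho^{-1}$, and a section of class $H^{1/4}$. So it belongs to the Smirnov class. Its boundary values are integrable by (7.10), so it belongs to $H^1$. Therefore
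$$a=\frac1{2\pi}\Bigl|\int_\Gamma F\eta\Bigr|\le\frac1{2\pi}\int_\Gamma|F|h\,d\xi\le\|F\|_*\int\frac{d\tau}\rho\le\|F\|_*.\tag{7.11}$$
Hence $a\le\mu_*(\rho,\chi)$.

### 7.2. Proof of Theorem 2.4: Part II

The limit $B/R_\rho$ of $\mathcal T_n$ is a competitor for $\chi$. We prove that its norm is at most $a$. At one-sided points this follows from (7.2). It remains to show that
$$|B(\xi)|+|B(\xi^*)|\le a\qquad\text{for a.e. two-sided }\xi.\tag{7.12}$$
We use the Duffin–Schaeffer inequality [3, §6.2]: an entire function of exponential type at most $\beta$, real and bounded in modulus by $a$ on $\mathbb R$, has modulus at most $a\cosh\beta y$ at $x+iy$.

For almost every two-sided $\xi$, the modulus $|R_\rho|$ has the non-tangential limit $\rho(\xi)>0$ at both $\xi$ and $\xi^*$. Fix such a point. Centre and rotate the flat coordinate so that
$$\Psi(\xi)=0,\qquad\Psi'(\xi)=1/b,\qquad\Psi'(\xi^*)=-1/b^*,\qquad b,b^*>0.$$
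Put $\widetilde T_n=\rho(\xi)T_{n,\rho}/\operatorname{cap}(E)^n$. By (7.2),
$$|\widetilde T_n|\le a_n\,\rho(\xi)\,e^{ng}/|R_\rho|\qquad\text{in }\Omega.\tag{7.13}$$
By (6.2), this gives $\log|\widetilde T_n(z)|\le C+Cn|z|$ for $|\operatorname{Im}z|\ge|\operatorname{Re}z|$ and $|z|\le r_1$, with $r_1$ small. Here the constants depend on $\xi$.

Using (7.13) on $L_{y_0}$ and the maximum principle, we also have $\log|\widetilde T_n|\le Cn$ on $\{g\le y_0\}$. Hence $\log|\widetilde T_n|\le C+C'n|\operatorname{Re}z|$ on the boundary of each of the two remaining quarter discs, and therefore inside them.

So the functions $\widetilde T_n(z/n)$ are locally uniformly bounded in $\mathbb C$. By (6.2) and (7.13), each limit $\varphi$ is an entire function with
$$|\varphi(z)|\le ae^{b\operatorname{Im}z}\quad(\operatorname{Im}z\ge0),\qquad|\varphi(z)|\le ae^{-b^*\operatorname{Im}z}\quad(\operatorname{Im}z\le0).$$
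Put $\beta=(b+b^*)/2$ and $\varphi_1(z)=c\,e^{i(b-b^*)z/2}\varphi(z)$. Choose $|c|=1$ so that $\varphi_1(iA)$ and $\overline{\varphi_1(-iA)}$ have the same argument. Then $|\varphi_1|\le ae^{\beta|\operatorname{Im}z|}$. The Duffin–Schaeffer inequality for $\frac12\bigl(\varphi_1(z)+\overline{\varphi_1(\bar z)}\bigr)$ gives
$$|\varphi_1(iA)|+|\varphi_1(-iA)|\le2a\cosh\beta A.$$
Multiplying by $e^{-\beta A}$ and using (6.1), we obtain
$$\limsup_n\Bigl(|B_n(\xi+iAb/n)|+|B_n(\xi^*+iAb^*/n)|\Bigr)\le a\,(1+e^{-2\beta A}).\tag{7.14}$$

Now restrict $\xi$ and $\xi^*$ to two fixed pieces. There $b$ and $b^*$ are continuous, and $\xi\mapsto\xi^*$ is bi-Lipschitz. We claim that $B_n(\xi+iAb(\xi)/n)\to B(\xi)$ weak-$*$ in $L^\infty$, for local branches.

For constant $b$, integrate over an interval and move the path up to a fixed height. The claim then follows from bounded convergence. For continuous $b$, approximate by simple functions and use the Cauchy estimate $|B_n(\xi+iy)-B_n(\xi+iy')|\le C|\log(y/y')|$.

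The same holds at $\xi^*$. Integrate (7.14) over an arbitrary measurable subset, using Fatou's lemma and the weak lower semicontinuity of the $L^1$ norm. This gives $|B(\xi)|+|B(\xi^*)|\le a(1+e^{-2\beta A})$ almost everywhere. Letting $A\to\infty$ proves (7.12).

Together with Part I, this shows that $a=\mu_*(\rho,\chi)$ and that $B/R_\rho$ is a minimiser. This is assertion 2.

### 7.3. Proof of Theorem 2.4: Part III

Every character has a zero-free section that is holomorphic up to $\Gamma$ and equals $1$ at $P_\infty$. Near the trivial character these sections can be chosen so that their moduli tend uniformly to $1$ [12, §5.1]. Multiplying competitors by them shows that $\mu_*(\rho,\cdot)$ is finite and continuous. Hence $a_n-\mu_*(\rho,\chi_n)\to0$ along each subsequence (7.3), which proves assertion 1.

For assertion 3, let $\chi$ be a limit point of $(\chi_n)$. This includes each $\chi_n$, because the powers of an element of a compact group are recurrent. A minimiser for $\chi$ exists by Part II.

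Let $F$ and $\widetilde F$ be two minimisers. Both give equality throughout (7.11), and hence in (7.10). So $F\eta$ and $\widetilde F\eta$ have the same constant argument on $\Gamma$, and their moduli have the same image under $\Psi_*$. The $H^1$ differential $\Theta=(F-\widetilde F)\eta$ therefore satisfies $\Psi_*(\Theta|_\Gamma)=0$.

- If the one-sided points have positive measure, then $\Theta$ vanishes almost everywhere on them. Hence $\Theta\equiv0$.
- On the sphere take $P_\infty=\infty$. Then $\int_\Gamma\Psi^k\Theta=0$, so $\operatorname{Res}_\infty z^k\Theta=0$ for all $k\ge0$. Again $\Theta\equiv0$.

Since $\eta\not\equiv0$, we get $F=\widetilde F$.

Finally, along (7.3), multiply $F_n$ by the zero-free section of character $\chi\chi_n^{-1}$ described above. This gives competitors for $\chi$ whose norms tend to $\mu_*(\rho,\chi)$. After multiplication by $R_\rho$ they are uniformly bounded. By weak-$*$ lower semicontinuity, as in Part II, each of their limits is a minimiser, and so equals $B/R_\rho$. Thus $\mathcal T_n-F_n\to0$ along (7.3), and hence along the whole sequence. ∎

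### 7.4. Proof of Corollary 2.5

Changing variables on each piece shows that the probability measure $\Psi_*(d\xi/2\pi)$ has density $\frac1{2\pi}\sum_{\Psi(\xi)=t}|\Psi'(\xi)|^{-1}$ with respect to length. Hence, for every competitor,
$$\frac1{2\pi}\int_\Gamma\frac{\rho|F|}p\,d\xi=\int_E\rho(t)\sum_{\Psi(\xi)=t}|F(\xi)|\ \Psi_*\Bigl(\frac{d\xi}{2\pi}\Bigr)(dt)\le\|F\|_* .$$
The same computation gives $\frac1{2\pi}\int_\Gamma p^{-1}d\xi\le2$, so $\log p$ is integrable.

Since $\int_\Gamma\log|F|\,d\xi\ge0$, Jensen's inequality bounds $\|F\|_*$ from below by the right side of (2.4). The outer function in the statement attains this bound. There is only one character, so Theorem 2.4 completes the proof. ∎

## 8. Worked out examples

### 8.1. Example 1: a non-rectifiable Jordan region

This example rests on the known behaviour of Chebyshev polynomials on Julia sets [11]. Let $J$ be the filled Julia set of $z^2-\frac12$. The polynomial has an attracting fixed point, so $J$ is a closed Jordan region. It has capacity $1$ and contains $0$ in its interior.

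Averaging a polynomial over $z\mapsto-z$ gives $t_{2n}(J)=t_n(J)$. Since $\pm\frac12(1+\sqrt3)\in J$,
$$W_{2^k}(J)=W_1(J)\ge\tfrac12(1+\sqrt3)>1 .$$
Widom's constant for a planar Jordan region is $1$. So the asymptotic formula does not extend to all Jordan regions.

The same happens in genus one. On $\mathbb C/(\mathbb Z+i\mathbb Z)$ with $P_\infty=0$, the set $E=\wp^{-1}(\varepsilon J)$ is a closed Jordan region for small $\varepsilon>0$. By [12, §10.2], $W_{2m}(E)=W_m(J)$ and $g=\frac12g_{\varepsilon J}\circ\wp$. So $\chi_{2m}$ is trivial and Widom's constant is again $1$, whereas $W_{2^k}(E)\ge\frac12(1+\sqrt3)$ for $k\geq1$.

### 8.2. Example 2: a non-contractible curve

On the same torus let $E=\{\operatorname{Im}z=\frac12\}$ and $\rho\equiv1$. Then $\Omega$ is an annulus, $g$ has one critical point $c=\frac12$, and every boundary point is two-sided. By symmetry, $d\mathcal G=\pm iu(x)\,dx$ on the two sides of $E$, with the same function $u>0$.

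Let $\Phi_c$ be the section with modulus $e^{g(\cdot,c)}$ and $\Phi_c(0)>0$. The differential $\eta=\Phi_c\,d\mathcal G$ has no zeros. By symmetry its character is $-1$, which is also $\chi_n$ for odd $n$. Every competitor for this character satisfies
$$e^{g(c)}=|\operatorname{Res}_0F\eta|\le\frac1{2\pi}\int_\Gamma|F|\,d\xi\le\tfrac12\|F\|_* .$$
For real $s$ with $|s|<\min u$, the competitor
$$F_s=e^{g(c)}\,\frac{d\mathcal G+is\,dz}{\eta}$$
has boundary moduli $e^{g(c)}(1\pm s/u)$. So each $F_s$ attains the bound. Theorem 2.4 gives
$$W_{2m+1}(E)\longrightarrow2e^{g(1/2)}.$$
Here the minimiser of (2.3) is not unique, so the additional hypothesis in part 3 of Theorem 2.4 cannot be omitted.
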